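\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\makeatletter\let\c@equation\c@thm\makeatother
\renewcommand{\theequation}{\thethm}
\renewcommand{\theenumi}{\alph{enumi}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\hN}{\widehat N}
\newcommand{\hc}{\widehat c}
\newcommand{\tg}{\widetilde g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mass}{mass}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Pf}{Pf}
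\DeclareMathOperator{\Yam}{Yam}
\DeclareMathOperator*{\av}{av}

\begin{document}

\title[The hyperbolic volume inequality in arbitrary codimension]
{Scalar curvature and the hyperbolic volume inequality\\
in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N$ be a closed oriented Riemannian $n$-manifold, $n\ge3$, with
scalar curvature at least $-n(n-1)$. Let $F$ map $N$ to a complete
manifold of arbitrary dimension with sectional curvature at most $-1$.
Under a spin condition we prove that the mass of the real homology class
$F_*[N]$ is at most the volume of $N$. Equality forces $N$ to be
hyperbolic and $F$ to be homotopic to a totally geodesic isometric
immersion. The inequality comes from a Schwarz lemma for scalar
curvature, valid for nonpositively curved targets of any dimension.
As an application, a totally geodesic complex submanifold of complex
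dimension at least two in a complex hyperbolic manifold has Yamabe
invariant at least that of any connected spin manifold homologous to it.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Background and statements of results}

Let $(N,g)$ be a closed connected oriented Riemannian manifold of
dimension $n\ge3$, let $M$ be a complete Riemannian manifold of dimension
$m\ge n$, and let $F\colon N\to M$ be a smooth map. The \emph{mass} of the
class $F_*[N]\in H_n(M;\R)$ is
\[
\mass(F)=\sup_\omega\int_N F^*\omega ,
\]
where $\omega$ runs through the closed $n$-forms whose value on every
orthonormal $n$-frame is at most $1$. By duality it is the infimum of the
volumes of the real cycles in this class.

Suppose that $\sec_M\le-1$. The real Schwarz lemma of Besson, Courtois and
Gallot \cite{BCG1,BCG2} gives $\mass(F)\le\vol(N)$ if $\Ric_g\ge-(n-1)g$,
whatever the dimension of $M$. The problem we study is whether the weaker
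bound $\scal_g\ge-n(n-1)$ suffices. For surfaces it does, by the
Gauss--Bonnet formula. When $M=N$ is hyperbolic and $F$ is the identity,
the question is Schoen's conjecture \cite{Sc}. Volume inequalities of this
kind for maps are among Gromov's problems \cite{Gr}; see also
\cite[Conjecture 4.3]{CJ}.

For $n=3$ one has Perelman's work \cite{Pe}, and for K\"ahler surfaces
there are LeBrun's sharp estimates \cite{Le}. In all dimensions the bound
for simplicial volume in \cite{OA} yields the inequality up to a factor
depending on $n$. Sharp results are known for the bottom of the spectrum
in place of the volume, see \cite{WZ}. The method of \cite{BCG2} does not
carry over, since the entropy bound on which it rests fails under a
scalar curvature bound \cite{KSX}.

Put $\Gamma=F_*\pi_1(N)\subseteq\pi_1(M)$. Our spin condition is
\begin{equation}\label{spin}
w_2(N)\ \text{ lies in the image of }\ H^2(\Gamma;\Z/2)\to H^2(N;\Z/2).
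\end{equation}
It holds if $N$ is spin. It also holds if $F$ is injective on $\pi_1$ and
the universal cover of $N$ is spin. Write $\scal^-=\max(-\scal,0)$. Our main
result is

\begin{thm}[Hyperbolic volume inequality]\label{main}
Suppose that $\sec_M\le-1$ and that \eqref{spin} holds. Then, for every
value of $m$,
\[
\mass(F)\ \le\ \int_N\Bigl(\frac{\scal_g^-}{n(n-1)}\Bigr)^{n/2}d\vol_g .
\]
In particular $\mass(F)\le\vol(N)$ if $\scal_g\ge-n(n-1)$.
\end{thm}

The constant is optimal in every codimension (Section~\ref{ex1}). The case
of codimension zero contains Schoen's conjecture. Our concern is with
positive codimension, where there is no degree and no given $n$-manifold
to compare $N$ with. A cycle of small volume has to be constructed.

\begin{thm}[The case of equality]\label{equal}
In the situation of Theorem~\ref{main}, suppose that
$\scal_g\ge-n(n-1)$ and $\mass(F)=\vol(N)$. Then $g$ has constant curvature
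$-1$, and $F$ is homotopic to a totally geodesic isometric immersion.
\end{thm}

To describe the cycle, write a linear map $P\colon T_xN\to T_yM$ as
$P=\sum_{i=1}^n s_i\,a_i\otimes b_i^*$, with $s_i\ge0$ and orthonormal
systems $(a_i)$, $(b_i)$. Put
\[
|P|_1=\sum_i s_i,\qquad J(P)=\prod_i s_i,\qquad
\sigma(P)=-\sum_{i\ne j}s_is_j\sec(a_i,a_j).
\]
The first is the \emph{trace norm}. The last is a contraction of the
curvature tensor with two copies of $S(P)=(PP^*)^{1/2}$, so it is
independent of the choices.

\begin{thm}[Schwarz lemma for scalar curvature]\label{schwarz}
Suppose that $\sec_M\le0$, that $\Gamma$ fixes no point at infinity of the
universal cover of $M$, and that \eqref{spin} holds. For every $\eta>0$
there are a compact set $Z\subseteq N$ with $\vol(N\setminus Z)\le\eta$ and
a Lipschitz map $f\colon Z\to M$ such that
\begin{enumerate}
\item $\sigma(df_x)\le-\scal_g(x)+\eta$ at almost every $x\in Z$ where
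$df_x$ is injective;
\item $\int_Zf^*\omega=\int_NF^*\omega$ for every closed $n$-form $\omega$
on $M$.
\end{enumerate}
\end{thm}

The proof has three steps. First we minimize $\int|du|_1$ in the homotopy
class of $F$. The limit $f$ of the minimizing sequence is in general
discontinuous. Second, a fixed point argument provides a small conformal
change of $g$ which makes the scalar curvature positive outside a set $Z$
on which the minimizer \emph{for the changed metric} is Lipschitz. Third,
we perturb the Dirac operator by Clifford multiplication with
$\lambda\log_yf$. The Euler--Lagrange equation absorbs the large negative
term in the square of this operator. Letting $y$ run through a small
transversal gives (a). Letting $y$ run through a cycle of dimension $m-n$
gives (b).

The Schwarz lemma is sharp for other targets as well. Let $\Yam$ denote the
Yamabe invariant. The following statement is analogous to the fact that
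complex curves minimize genus in their homology class.

\begin{thm}[Yamabe invariants in a homology class]\label{thom}
Let $M$ be complex hyperbolic, with holomorphic sectional curvature $-4$.
Let $\Sigma$ be a closed connected totally geodesic immersed complex
submanifold of real dimension $n\ge4$. If $F\colon N\to M$ satisfies
\eqref{spin} and $F_*[N]=[\Sigma]$ in $H_n(M;\R)$, then
\[
\Yam(N)\ \le\ \Yam(\Sigma)=-n(n+2)\vol(\Sigma)^{2/n}.
\]
\end{thm}

We do not remove \eqref{spin}. Also, the results concern real homology. We
make no claim about torsion classes, or about the least volume of a map
homotopic to $F$.

Several tools are borrowed. The perturbation is the one of Witten
\cite{Wi} and of the theory of Callias operators \cite{An,Bu}, and its use
for nonpositively curved targets is close to \cite{GL}. The concentration
estimate and the oscillator model are as in \cite{Wi} and
\cite[Section 1]{LR}. Energies of trace norm type were studied for surfaces
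in \cite{TV,BMS}, and the trace norm enters Dirac estimates in \cite{Br}.
Lipschitz truncation by a maximal function comes from \cite{AF}. Conformal
changes are used to deal with singular sets in \cite{LM}. The averaging in
Section~\ref{s5} is in the manner of \cite{KS}.

The plan of the paper is:

\smallskip
\begin{tabular}{ll}
\ref{s1} & Minimizing the trace norm energy\\
\ref{s2} & Choosing the conformal factor\\
\ref{s3} & Perturbing the Dirac operator by the minimizer\\
\ref{s4} & The cycle carried by the minimizer\\
\ref{s5} & The case of equality\\
\ref{s6} & Examples\\
& \ref{ex1}\ \ Sharpness and minimizing submanifolds\\
& \ref{ex2}\ \ Cycles in complex hyperbolic manifolds\\
& References
\end{tabular}

\section{Minimizing the trace norm energy}\label{s1}

We work under the hypotheses of Theorem~\ref{schwarz} until it is proved.
Let $X$ be the universal cover of $M$. We may replace $M$ by $X/\Gamma$.
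Let $\hN\to N$ be the covering with deck group $\Gamma$, and lift $F$ to an
equivariant map $F\colon\hN\to X$. This map is proper. We use the same
letter for an equivariant object and its quotient.

An equivariant map $u\colon\hN\to X$ is the same as a section $\log_Fu$ of
$F^*TM$ over $N$. This defines the Sobolev classes of such maps. Each
bounded neighborhood of $F(\hN)$ is relatively compact modulo $\Gamma$, so
all geometric quantities are bounded there. Fix $p=2n$ and a positive
$t_0<1$ smaller than the convexity radius of $g$. Balls and integrals refer
to $g$ unless otherwise stated. We write $\av$ for an average and $|P|$ for
the Hilbert--Schmidt norm.

For $y\in X$ put $r_y=d(y,\cdot)$ and
\[
H_y=\Hess\tfrac12r_y^2,\qquad L_y=d\log_y,\qquad
G_y=H_y-\tfrac12(I+L_y^*L_y).
\]
The comparison theorems give $H_y\ge I\ge L_y^*L_y$. Thus $\log_y$ is
$1$-Lipschitz and $G_y\ge0$. At a point $y'$ with $v=\log_{y'}y$, the
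expansion of Jacobi fields gives $H_y=I-\frac13R(\cdot,v)v$ and
$L_y^*L_y=I+\frac13R(\cdot,v)v$ up to $O(|v|^3)$. Hence
\begin{equation}\label{Gexp}
G_y(y')=-\tfrac12R(\cdot,v)v+O(|v|^3).
\end{equation}
From $|L_yP|_1\le\sum s_i|L_ya_i|\le\frac12\sum s_i(1+|L_ya_i|^2)$ we get
\begin{equation}\label{LP}
|L_yP|_1\le\tfrac12\tr\bigl((I+L_y^*L_y)S(P)\bigr)
=\tr(H_yS(P))-\tr(G_yS(P)).
\end{equation}

For a continuous weight $w\colon N\to[\frac12,2]$, a number $\eps\in(0,t_0)$
and an equivariant $W^{1,p}$ map $u$ define
\[
E_{w,\eps}(u)=\int_N w\tr(du^*du+\eps^2)^{1/2}
+\frac\eps p|du|^p+\frac\eps2d(u,F)^2,
\qquad e(w)=\inf_u\int_Nw|du|_1 .
\]
Put $Q=du\,(du^*du+\eps^2)^{-1/2}$. Its operator norm is at most $1$. The
endomorphism $du\,Q^*$ is nonnegative and satisfies
$|du\,Q^*-S(du)|_1\le n\eps$.

\begin{lem}\label{min}
The functional $E_{w,\eps}$ has a unique minimizer $u=u_{w,\eps}$, which
depends continuously on $w$ in the uniform topologies. The minimum is
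bounded independently of $w$ and $\eps$. If $V$ is a $W^{1,p}$ vector field
along $u$, either equivariant or compactly supported, then
\begin{equation}\label{EL}
\int\langle wQ+\eps|du|^{p-2}du,\nabla V\rangle
=\eps\int\langle\log_uF,V\rangle ,
\end{equation}
the integrals being over $N$ or $\hN$ respectively.
\end{lem}

\begin{proof}
The bound follows by comparison with $F$. By Morrey's inequality a
minimizing sequence has a subsequence converging uniformly and weakly in
$W^{1,p}$. The part $W(du)$ of the integrand which involves $du$ is smooth
and convex, since $\tr(P^*P+\eps^2)^{1/2}$ is the trace norm of the map
$(P,\eps I)$. So the limit is a minimizer, and \eqref{EL} is its first
variation.

Along a geodesic homotopy the differential satisfies $P''=\mathcal RP$ in a
parallel frame, with $\mathcal R\ge0$. Since $P\,DW(P)^*\ge0$,
\[
W(P)''=D^2W(P',P')+\tr\bigl(\mathcal R\,P\,DW(P)^*\bigr)\ge0 .
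\]
The term $d(u,F)^2$ is strictly convex along geodesics, which gives
uniqueness. If $w_i\to w$, the minimizers are bounded in $W^{1,p}$ and each
limit point minimizes $E_{w,\eps}$. This gives continuity.
\end{proof}

\begin{lem}\label{seq}
Let $w_k\to w$ uniformly and $\eps_k\to0$. Put $u_k=u_{w_k,\eps_k}$, with
corresponding fields $Q_k$. There are constants $C,D$, independent of the
sequence, with the following properties.
\begin{enumerate}
\item $\int_Nw|du_k|_1\to e(w)$ and $\eps_k\int_N|du_k|^p\to0$.
\item For $x\in\hN$, $y\in X$ and $0<t\le t_0$,
\[
\limsup_k\sup_{B(x,t/2)}d(u_k,y)\le C\limsup_k\av_{B(x,t)}d(u_k,y).
\]
\item $d(u_k,F)\le D$ for large $k$, and a subsequence of $u_k$ converges
almost everywhere.
\item $\int w\langle Q_k,\nabla V_k\rangle\to0$ if the fields $V_k$ along
$u_k$ are equivariant or supported in a fixed compact set, and
$\|V_k\|_\infty$, $\|\nabla V_k\|_1$ and
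$\|\nabla V_k\|_p/(1+\|du_k\|_p)$ are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
For each fixed $u$ we have
$E_{w_k,\eps_k}(u_k)\le E_{w_k,\eps_k}(u)\to\int w|du|_1$. This proves (a).

Choose a finite symmetric generating set of $\Gamma$. Let $U\subseteq\hN$ be
a compact connected smooth domain which contains the $1$-neighborhood of a
fundamental domain and its translates by the generators. By the Poincar\'e
inequality there are $y_k\in X$ with $\int_Ud(u_k,y_k)\le C$. By
equivariance the generators move $y_k$ by a bounded amount. The set of
points with this displacement bound is closed and convex. If it were
unbounded, it would contain a ray whose endpoint is fixed by $\Gamma$. So
the $y_k$ are bounded. Using Morrey's inequality we conclude
\begin{equation}\label{crude}
\int_Nd(u_k,F)\le C,\qquad \sup d(u_k,F)\le C\eps_k^{-1/p}.
\end{equation}

For (b) drop the index $k$ and put $r=(d(u,y)^2+\eps)^{1/2}$. Insert
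$V=\chi^pr^{\alpha-1}(\grad\frac12r_y^2)(u)$ in \eqref{EL}, where
$\alpha\ge1$ and $0\le\chi\le1$ is supported in $B(x,t)$. The covariant
derivative of $V$ in the target variable is symmetric and at least
$\chi^pr^{\alpha-1}I$. Therefore
\[
\int\chi^pr^{\alpha-1}\bigl(w(|du|_1-n\eps)+\eps|du|^p\bigr)
\le C\int r^\alpha\bigl(\chi^p+\chi^{p-1}|d\chi|(1+\eps|du|^{p-1})\bigr).
\]
Young's inequality and $\eps\le r$ give
\[
\int\chi^pr^{\alpha-1}|du|
\le C\int r^\alpha\bigl(\chi^p+|d\chi|+\eps r^{p-1}|d\chi|^p\bigr).
\]
By \eqref{crude} we have $\eps r^{p-1}\le t^{p-1}$ on $B(x,t)$ for large $k$.
Let $B_j$ be the concentric ball of radius $(1+2^{-j})t/2$. Take $\chi$
supported in $B_j$ and equal to $1$ on $B_{j+1}$, with $|d\chi|\le C2^j/t$.
The Sobolev inequality for $\chi^pr^\alpha$ yields
\[
\|r^\alpha\|_{L^{n/(n-1)}(B_{j+1})}
\le C\alpha\,2^{jp}t^{-1}\|r^\alpha\|_{L^1(B_j)} .
\]
Iteration with $\alpha=(n/(n-1))^j$ gives
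$\sup_{B(x,t/2)}r\le C\av_{B(x,t)}r$, and (b) follows.

The bound in (c) follows from (b) and \eqref{crude}. The sections
$\log_Fu_k$ are then bounded in $W^{1,1}$, so a subsequence converges almost
everywhere. Finally (d) follows from \eqref{EL}, (a), (c) and H\"older's
inequality.
\end{proof}

\section{Choosing the conformal factor}\label{s2}

If $\tg=e^{2\varphi}g$ and $w=e^{(n-1)\varphi}$, then $\int w|du|_1$ is the
trace norm energy for the metric $\tg$.

\begin{prop}\label{fix}
For every small $\eta>0$ there are a function $\varphi\in W^{2,p}(N)$, a
sequence $u_k$ as in Lemma~\ref{seq} with $w=e^{(n-1)\varphi}$ which
converges almost everywhere to a map $f$, a compact set $Z\subseteq N$ and
a constant $\Lambda$ such that
\begin{enumerate}
\item $|\varphi|\le\eta$ and $\vol(N\setminus Z)\le\eta$;
\item the scalar curvature of $\tg=e^{2\varphi}g$ is bounded, is at least
$\scal_g-\eta$ almost everywhere, and is at least $1$ almost everywhere
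outside $Z$;
\item $f|_Z$ is Lipschitz, and for $x\in Z$ and $0<t\le t_0/2$
\[
\limsup_k\sup_{B(x,t)}d(u_k,f(x))\le\Lambda t .
\]
\end{enumerate}
\end{prop}

\begin{proof}
The set $\mathcal K=\{q\in L^\infty(N)\mid 0\le q\le1,\ \int q\le\delta\}$ is
convex, and compact and metrizable in the weak-$*$ topology. For
$q\in\mathcal K$ let $\varphi_q$ be the solution with mean zero of
\[
-2(n-1)\Delta\varphi_q=(\|\scal_g\|_\infty+2)(q-\av q),
\]
where $\Delta=\operatorname{div}\grad$. By the $W^{2,p}$ estimate,
$q\mapsto\varphi_q$ is continuous into $C^1$, and $\|\varphi_q\|_{C^1}\to0$
uniformly as $\delta\to0$. The scalar curvature of $e^{2\varphi}g$ is
\[
e^{-2\varphi}\bigl(\scal_g-2(n-1)\Delta\varphi-(n-1)(n-2)|d\varphi|^2\bigr).
\]
Fix $\delta\le\eta$ so small that $|\varphi_q|\le\eta$, and that this
expression is at least $\scal_g-\eta$ almost everywhere and at least $1$
where $q=1$. Put $w_q=e^{(n-1)\varphi_q}$.

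For an equivariant map $u$ put
\[
\mu_t(u)(x)=\frac1t\av_{x',x''\in B(x,t)}d(u(x'),u(x'')).
\]
The Poincar\'e inequality gives $\mu_t(u)(x)\le C\av_{B(x,t)}|du|$. By the
weak type maximal inequality and the energy bound of Lemma~\ref{min}, there
is $\Lambda_0$ such that $\{\sup_{t\le t_0}\mu_t(u_{w,\eps})>\Lambda_0\}$ has
volume at most $\delta$ for all $w$ and $\eps$. Hence
\[
\Theta_\eps(q)=\min\Bigl(1,\
\bigl(\max_{\eps\le t\le t_0}\mu_t(u_{w_q,\eps})-\Lambda_0\bigr)_+\Bigr)
\]
maps $\mathcal K$ to itself. It is continuous by Lemma~\ref{min}. By the
Schauder--Tychonoff theorem it has a fixed point $q_\eps$.

Choose $\eps_k\to0$ such that $q_k=q_{\eps_k}$ converges weak-$*$ to some
$q$, and the corresponding minimizers $u_k$ converge almost everywhere to
some $f$. Put $\varphi=\varphi_q$ and
\[
Z=\{x\mid \mu_t(f)(x)\le\Lambda_0+1\text{ for all }0<t\le t_0\}.
\]
This set is closed. If $x\notin Z$, there is a fixed $t$ such that
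$\mu_t(u_k)(x)>\Lambda_0+1$ for large $k$. So $q_k(x)=1$ for large $k$.
Therefore $q=1$ almost everywhere outside $Z$, which proves (a) and (b).

For $x\in Z$ choose $y_t\in X$ with
$\av_{B(x,t)}d(f,y_t)\le(\Lambda_0+1)t$. Comparing the radii $t$ and $t/2$
shows that $y_t$ converges as $t\to0$. Redefine $f(x)$ to be the limit. By
Lebesgue's theorem this changes $f$ on a null set only. We get
$\av_{B(x,t)}d(f,f(x))\le C(\Lambda_0+1)t$. Comparing overlapping balls shows
that $f|_Z$ is Lipschitz, and Lemma~\ref{seq}(b) gives the rest of (c).
\end{proof}

Fix these data. In the rest of this section and in Sections~\ref{s3} and
\ref{s4}, constants may depend on them. Write $S_k=S(du_k)$. Let
$A\subseteq Z$ be the set of density points of $Z$ at which $f|_Z$ is
differentiable and which are Lebesgue points of $1_Z\,df$. The set
$Z\setminus A$ is null.

Let $x\in A$ and $P=df_x$. In normal coordinates at $x$ and $f(x)$ we have
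\begin{equation}\label{diff}
\limsup_k\sup_{|\xi|\le t}|u_k(\xi)-P\xi|=o(t),\qquad
\operatorname*{ess\,sup}_{|\xi|\le t}|f(\xi)-P\xi|=o(t).
\end{equation}
Indeed, fix $\theta>0$. For small $t$ the ball $B(x,t)$ is covered by finitely
many balls of radius $\theta t$ centered in $Z$. Apply
Proposition~\ref{fix}(c) to each of them and use the differentiability of
$f|_Z$.

\begin{lem}\label{lsc}
Let $U\subseteq\hN$ be open and relatively compact. Let $C_k$ be uniformly
bounded fields of nonnegative endomorphisms along $u_k|_U$, and let
$C_\infty$ be such a field along $f|_{U\cap Z}$. Suppose that for
$x\in U\cap Z$ and $\theta>0$ we have $C_k\ge C_\infty(x)-\theta$ on a fixed
neighborhood of $x$ for all large $k$, in an orthonormal frame near $f(x)$.
Then
\[
\liminf_k\int_U\tr(C_kS_k)\ge\int_{U\cap Z}\tr\bigl(C_\infty S(df)\bigr).
\]
\end{lem}

\begin{proof}
Let $x\in A\cap U$ and $P=df_x$. Use normal coordinates and radially parallel
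orthonormal frames. Let $\chi_t$ be the rescaling to radius $t$ of a fixed
radially decreasing bump function, normalized to have integral $1$. Below,
$o(1)$ refers to letting first $k\to\infty$ and then $t\to0$.

Apply Lemma~\ref{seq}(d) to $V_k=\chi_t(u_k-P\xi)$. We have
\[
\nabla V_k=\chi_t(du_k-P)+(u_k-P\xi)\otimes d\chi_t+O(t)\chi_t(1+|du_k|).
\]
Since $\langle Q_k,du_k\rangle\ge|du_k|_1-n\eps_k$ and
$\langle Q_k,P\rangle\le|P|_1$, we get from \eqref{diff} and the continuity
of $w$ that $\int\chi_t|du_k|_1\le|P|_1+o(1)$. Integration by parts and
\eqref{diff} also give $\int\chi_t\,du_k=P+o(1)$.

Choose an isometric embedding $O\colon\R^n\to\R^m$ with $PO^*=S(P)$. For any
$T=\sum s_i\,a_i\otimes b_i^*$,
\[
|S(T)-TO^*|^2=\sum s_i^2|a_i-Ob_i|^2
\le2|T|_1\bigl(|T|_1-\langle O,T\rangle\bigr).
\]
We have shown that $\int\chi_t(|du_k|_1-\langle O,du_k\rangle)=o(1)$. So the
Cauchy--Schwarz inequality gives $\int\chi_tS_k=S(P)+o(1)$.

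It follows that any weak limit of the measures $\tr(C_kS_k)\,d\vol$ has
density at least $\tr(C_\infty S(df))$ almost everywhere on $U\cap Z$. These
measures are nonnegative, so the lemma follows.
\end{proof}

\section{Perturbing the Dirac operator by the minimizer}\label{s3}

Fix $y\in X$. On an open subset of $\hN$ consider a bundle of Clifford
modules for $\tg$ which is locally the spinor bundle tensored with a trivial
flat bundle. Suppose that it carries parallel self-adjoint endomorphisms
$\hc(v)$, linear in $v\in T_yX$, which anticommute with Clifford
multiplication $c$ and satisfy $\hc(v)^2=|v|^2$. Let $D_N$ be its Dirac
operator. For $\lambda>0$ put
\[
z_y=\log_yf,\qquad \cB_{y,\lambda}=D_N+\lambda\hc(z_y).
\]
Norms of spinors refer to $\tg$. This metric is $C^1$, and the Lichnerowicz
formula holds for it in integrated form, by approximation of $\varphi$ in
$W^{2,p}$.

\begin{prop}\label{lich}
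Every compactly supported $\psi$ of class $H^1$ satisfies
\[
\|\cB_{y,\lambda}\psi\|^2\ge\int\Bigl(\tfrac14\scal_{\tg}
+\lambda\,1_Z\,e^{-\varphi}\tr\bigl(G_y(f)S(df)\bigr)\Bigr)|\psi|^2\,
d\vol_{\tg}.
\]
\end{prop}

\begin{proof}
By density we may assume that $\psi$ is smooth. Put $\rho=|\psi|^2$ and
$z_k=\log_yu_k$. The anticommutator of $D_N$ and $\hc(z_k)$ is
$\sum c(e_i)\hc(dz_k(e_i))$. In singular value frames one sees that its norm
is at most the trace norm of $dz_k$ for $\tg$. Hence
\[
\|(D_N+\lambda\hc(z_k))\psi\|^2\ge
\int\bigl(|\nabla\psi|^2+\tfrac14\scal_{\tg}\rho+\lambda^2|z_k|^2\rho\bigr)
d\vol_{\tg}-\lambda\int w\rho\,|L_y\,du_k|_1 .
\]
Lemma~\ref{seq}(d), applied to $V_k=\rho\,(\grad\frac12r_y^2)(u_k)$, gives
\begin{align*}
\lambda\int w\rho\tr(H_yS_k)
&\le\lambda\int|z_k|\,|d\rho|_{\tg}\,d\vol_{\tg}+o(1)\\
&\le\int\bigl(|\nabla\psi|^2+\lambda^2|z_k|^2\rho\bigr)d\vol_{\tg}+o(1).
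\end{align*}
Together with \eqref{LP} this yields
\[
\|(D_N+\lambda\hc(z_k))\psi\|^2\ge\tfrac14\int\scal_{\tg}\rho\,d\vol_{\tg}
+\lambda\int w\rho\tr\bigl(G_y(u_k)S_k\bigr)-o(1).
\]
The left side converges to $\|\cB_{y,\lambda}\psi\|^2$ by dominated
convergence. By Proposition~\ref{fix}(c), Lemma~\ref{lsc} applies to
$C_k=w\rho\,G_y(u_k)$.
\end{proof}

\begin{lem}\label{gap}
For every $b>0$ there is $\lambda_0$, independent of $y$, with the following
property. If $\lambda\ge\lambda_0$, if $\psi\in H^1$ has compact support, and
if $|z_y|\ge b$ on $Z\cap\operatorname{supp}\psi$, then
$\|\cB_{y,\lambda}\psi\|\ge\frac14\|\psi\|$.
\end{lem}

\begin{proof}
Put $\ell=\lambda^{-1/2}$ and let $x\in Z\cap\operatorname{supp}\psi$. By
Proposition~\ref{fix}(c), $|z_y-z_y(x)|\le2\Lambda\ell$ almost everywhere on
$B(x,2\ell)$. Let $\chi$ be supported in this ball and equal to $1$ on
$B(x,\ell)$, with $|d\chi|\le2/\ell$. The endomorphism $\hc(z_y(x))$
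anticommutes with $D_N$. Therefore
\[
\lambda b\|\chi\psi\|\le\|(D_N+\lambda\hc(z_y(x)))\chi\psi\|
\le\|\cB_{y,\lambda}\psi\|_{B(x,2\ell)}+C\lambda^{1/2}\|\psi\|_{B(x,2\ell)} .
\]
Sum the squares over a maximal $\ell$-separated subset of
$Z\cap\operatorname{supp}\psi$ to get
\[
\|\psi\|_{L^2(Z)}^2\le Cb^{-2}\bigl(\lambda^{-2}\|\cB_{y,\lambda}\psi\|^2
+\lambda^{-1}\|\psi\|^2\bigr).
\]
Propositions~\ref{lich} and \ref{fix}(b) give
$\|\cB_{y,\lambda}\psi\|^2\ge\frac14\|\psi\|^2-C\|\psi\|^2_{L^2(Z)}$. The two
inequalities imply the lemma.
\end{proof}

Next we produce spinors which are almost annihilated by $\cB_{y,\lambda}$.
We use the following standard form of the Callias index theorem. Let $W$ be
a complete oriented Riemannian $m$-manifold. Let $E$ be an oriented
Euclidean bundle of rank $m$ with a metric connection, and suppose that
$TW\oplus E$ is spin. On the graded spinor bundle of $TW\oplus E$ let $D_W$
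be the Dirac operator, and put $\hc(v)=ic(v)$ for $v\in E$. If $\Phi$ is a
smooth section of $E$ and $|\Phi|^2-|\nabla\Phi|_1$ is uniformly positive
outside a compact set, then $D_W+\hc(\Phi)$ is Fredholm. Up to sign, its
graded index is the algebraic number of zeros of $\Phi$. See
\cite{An,Bu,GL} for the Fredholm property and the invariance of the index;
its value is found by localization at the zeros as in \cite{Wi}.

From now on assume that $M$ is oriented. This costs nothing, since the two
assertions of Theorem~\ref{schwarz} about $f$ can be checked after passing
to a subgroup of index two in $\Gamma$. Let $Y$ be an oriented manifold of
dimension $m-n$ without boundary, and let $h\colon Y\to M$ be smooth. Let
$\widehat Y\to Y$ be the pullback of $X\to M$, and put
\[
\cP(Y)=(\hN\times\widehat Y)/\Gamma .
\]
This is an oriented $m$-manifold which fibers over $Y$ with fiber $\hN$. Let
$E$ be the pullback of $h^*TM$, with the pulled back connection. It has the
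measurable section
\[
z(x,y)=\log_{h(y)}f(x),
\]
which is smooth in $y$ with locally bounded derivatives. The spinor bundle
of $T\cP(Y)\oplus E$, where it exists, restricts on each fiber to a bundle of
the kind considered above.

\begin{prop}\label{quasi}
Let $\Omega\subseteq\cP(Y)$ be a compact domain with smooth boundary on which
$T\Omega\oplus E$ is spin. Let $z_0$ be a smooth section of $E|_\Omega$
without zeros on $\partial\Omega$, whose algebraic number of zeros is
nonzero. Suppose that $|z-z_0|\le\frac12|z_0|$ almost everywhere near
$\partial\Omega$. Then for large $\lambda$ there are $y_\lambda\in\widehat Y$
and unit spinors $\psi_\lambda\in H^1$, compactly supported in the part of
the fiber over $y_\lambda$ which lies in the interior of $\Omega$, such that
\[
\|\cB_{h(y_\lambda),\lambda}\psi_\lambda\|\to0\qquad(\lambda\to\infty).
\]
\end{prop}

\begin{proof}
Give $\cP(Y)$ the local product metric $\tg+R^2g_Y$, with $R\ge1$. Its Dirac
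operator is $D_R=D_N+R^{-1}D_Y$. Suppose first that $\tg$ is smooth. The
constants below depend neither on $R$ nor on the higher derivatives of
$\varphi$.

Choose a collar $U$ of $\partial\Omega$ on which $|z_0|$ is bounded below and
$|z-z_0|\le\frac12|z_0|$. Choose a smooth function $0\le\kappa\le1$ which
vanishes exactly on $\partial\Omega$ and equals $1$ outside a much thinner
collar. Then $\kappa D_R\kappa$ is unitarily equivalent to the Dirac operator
of the complete metric $\kappa^{-4}(\tg+R^2g_Y)$ on the interior of $\Omega$.
Put $\cA=\kappa D_R\kappa+\lambda\hc(z)$.

The anticommutator of $\kappa D_R\kappa$ and $\hc(z_0)$ is bounded. So for
$\psi$ supported in $U$,
\begin{equation}\label{barrier}
\|\cA\psi\|\ge\|(\kappa D_R\kappa+\lambda\hc(z_0))\psi\|
-\tfrac\lambda2\bigl\||z_0|\psi\bigr\|
\ge\tfrac\lambda2\bigl\||z_0|\psi\bigr\|-C\lambda^{1/2}\|\psi\| .
\end{equation}
The same estimate holds along the segment from $z_0$ to $z$. For large
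$\lambda$ these operators are therefore Fredholm, and they are bounded
perturbations of one another. By the index theorem, $\cA$ has a unit vector
$\psi$ in its kernel.

If $\chi_1$ is a fixed cutoff function supported in $U$, then
$\|\cA(\chi_1\psi)\|\le C$. Hence $\|\chi_1\psi\|\le C/\lambda$ by
\eqref{barrier}. Choose $\chi$ supported in $\{\kappa=1\}$ such that
$1-\chi$ is supported in $U$, and take $\chi_1=1$ on the support of $1-\chi$.
Then $\psi'=\chi\psi$ satisfies
\begin{equation}\label{almost}
\|\psi'\|\ge1-C/\lambda,\qquad\|(D_R+\lambda\hc(z))\psi'\|\le C/\lambda .
\end{equation}
For our actual metric, approximate $\varphi$ in $C^1$ by smooth functions,
keeping $\lambda$ and $R$ fixed. The resulting spinors $\psi'$ have supports
in a fixed compact set and are bounded in $H^1$. So \eqref{almost} persists,
with a larger $C$.

Finally, $D_Y$ anticommutes with $D_N$, and its anticommutator with $\hc(z)$
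is bounded on $\Omega$. Writing $\cB$ for the fiberwise operator, we get
\[
\|\cB\psi'\|^2\le\|(D_R+\lambda\hc(z))\psi'\|^2+C\lambda R^{-1}\|\psi'\|^2 .
\]
Take $R=\lambda^2$. By Fubini's theorem, the normalized restriction of
$\psi'$ to some fiber has the required property.
\end{proof}

\section{The cycle carried by the minimizer}\label{s4}

\begin{proof}[Proof of Theorem~\ref{schwarz}(a)]
Let $x_0\in A$ be a point where $df$ is injective, and put $y_0=f(x_0)\in X$.
Take normal coordinates $\xi$ at $x_0$, scaled to be orthonormal for $\tg$ at
that point. In these coordinates the differential is
$P=e^{-\varphi(x_0)}df_{x_0}$. Choose the axes so that
$P\xi=\sum s_i\xi_ia_i$.

Let $Y\subseteq X$ be a small disc, parametrized as $\exp_{y_0}\zeta$ with
$\zeta$ orthogonal to the range of $P$. Then $\cP(Y)=\hN\times Y$. In a
radially parallel frame, \eqref{diff} gives
\[
z=z_0+o(|\xi|+|\zeta|),\qquad z_0=P\xi-\zeta,
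\]
for all $\zeta$ and all $\xi$ outside a null set. The map $z_0$ is a linear
isomorphism. So $|z-z_0|\le\frac12|z_0|$ on a small ball $\Omega$, and
Proposition~\ref{quasi} applies. It gives points $y_\lambda\in Y$ and unit
spinors $\psi_\lambda$.

Put $\ell=\lambda^{-1/2}$. The argument for \eqref{barrier}, applied in a
single fiber, gives $\||z_0|\psi_\lambda\|\le C\ell$. Hence
$y_\lambda=\exp_{y_0}(\ell\zeta_\lambda)$ with $\zeta_\lambda$ bounded, and the
rescaled spinors $\ell^{n/2}\psi_\lambda(\ell\xi)$ have bounded second
moments. By the elliptic estimate they are locally bounded in $H^1$. Along a
subsequence $\zeta_\lambda\to\zeta$, and the rescaled spinors converge in $L^2$
to a unit spinor $\psi_\infty$ on $\R^n$ with
$(D_{\R^n}+\hc(P\xi-\zeta))\psi_\infty=0$. The square of this operator is
\[
\Bigl(-\Delta+\sum s_i^2\xi_i^2\Bigr)+|\zeta|^2+\sum s_i\,c(\partial_i)\hc(a_i).
\]
The oscillator has lowest eigenvalue $\sum s_i$, and the last term is at
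least $-\sum s_i$. So $\zeta=0$, and $|\psi_\infty|^2$ is the Gaussian density
proportional to $\exp(-\sum s_i\xi_i^2)$. In particular
$\int\xi_i\xi_j|\psi_\infty|^2=\delta_{ij}/(2s_i)$.

Insert $\psi_\lambda$ in Proposition~\ref{lich}. Use \eqref{Gexp}, the fact
that $x_0$ is a Lebesgue point, Proposition~\ref{fix}(b) and Fatou's lemma.
We obtain
\begin{align*}
0&\ge\tfrac14(\scal_g(x_0)-\eta)
-\tfrac12\int\sum_js_j\langle R(a_j,P\xi)P\xi,a_j\rangle\,|\psi_\infty|^2d\xi\\
&=\tfrac14\bigl(\scal_g(x_0)-\eta+\sigma(P)\bigr).
\end{align*}
Thus $\sigma(df_{x_0})\le e^{2\varphi(x_0)}(\eta-\scal_g(x_0))$. Since
$|\varphi|\le\eta$, this is assertion (a), with $\eta$ replaced by a fixed
multiple of itself.
\end{proof}

For (b) choose $\beta\in H^2(M;\Z/2)$ with $F^*\beta=w_2(N)$, using
\eqref{spin}. Let $K\subseteq M$ be the closed $5D$-neighborhood of $F(N)$,
with $D$ as in Lemma~\ref{seq}.

\begin{defn}
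A map $h\colon Y\to M$ as in Section~\ref{s3} is \emph{admissible} if $Y$ is
spin, $h^{-1}(K)$ is compact, and $h^*(\beta+w_2(M))=0$. It is \emph{generic}
if, whenever $x\in Z$ and $f(x)=h(y)$, the point $x$ lies in $A$ and the
ranges of $df_x$ and $dh_y$ are complementary.
\end{defn}

If $h$ is admissible and generic, these pairs $(x,y)\in Z\times Y$ form a
compact discrete set. Let $f\cdot Y$ be their number, counted with the usual
signs. Let $F\cdot Y$ be the homological intersection number.

\begin{lem}\label{inter}
If $h$ is admissible and generic, then $f\cdot Y=F\cdot Y$.
\end{lem}

\begin{proof}
The two maps $\cP(Y)\to M$ induced by $F$ and by $h$ are homotopic along
geodesics. So $w_2(T\cP(Y)\oplus E)$ is the pullback of
$h^*(\beta+w_2(M))$, which vanishes.

The section $z_F(x,y)=\log_{h(y)}F(x)$ is smooth, and $|z-z_F|\le D$. Choose
a regular value $a\in(3D,4D)$ of $|z_F|$. The domain $\{|z_F|\le a\}$ is
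compact, and the algebraic number of zeros of $z_F$ in it is $\pm F\cdot Y$.
Remove a small open ball around each of the finitely many zeros of $z$ with
$x\in Z$. Call the result $\Omega$.

Choose a smooth section $z_0$ which equals $z_F$ near the outer boundary, and
equals the linearization of $z$ near the boundary of each ball. By
\eqref{diff}, $|z-z_0|\le\frac12|z_0|$ near $\partial\Omega$. The algebraic
number of zeros of $z_0$ is $\pm(F\cdot Y-f\cdot Y)$.

On the compact part of $\Omega$ where $x\in Z$, the section $z$ is continuous
and nonzero. Hence it is bounded away from zero there. If
$f\cdot Y\ne F\cdot Y$, Proposition~\ref{quasi} would contradict
Lemma~\ref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schwarz}(b)]
Put $T(\omega)=\int_Zf^*\omega-\int_NF^*\omega$. This depends only on
$\omega|_K$.

First consider exact forms. By a partition of unity it suffices to treat
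$\omega=dv_1\wedge\dots\wedge dv_n$, where $v\colon M\to\R^n$ has compact
support in a coordinate ball. For almost every $a\in\R^n$ the set
$Y_a=v^{-1}(a)$ is a closed submanifold of the ball with trivial normal
bundle. So it is admissible. For almost every $a$ it is generic, by the area
formula for $v\circ f$. The area formula and Lemma~\ref{inter} give
\[
T(\omega)=\int_{\R^n}(f\cdot Y_a-F\cdot Y_a)\,da=0 .
\]

Let $M_0\subseteq M$ be a compact smooth domain with $K$ in its interior. By
what we have shown, $T$ is a functional on
$H^n(M_0;\R)\cong H_{m-n}(M_0,\partial M_0;\R)$. This space is spanned by maps
$h\colon(Y,\partial Y)\to(M_0,\partial M_0)$ of compact stably framed
manifolds with $h^*(\beta+w_2(M))=0$. Indeed, framed bordism is rationally
homology, and passing to the homotopy fiber of a map to $K(\Z/2,2)$ does not
change rational homology. The restriction of such an $h$ to the interior of
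$Y$ is admissible.

Remove a thin collar, disjoint from $K$, from $M_0$ to obtain $M_1$. Compose
$h$ with flows of finitely many vector fields which are supported in the
interior of $M_0$ and span $TM$ over $M_1$. This gives admissible maps $h_a$,
with $a$ in a small Euclidean ball, such that $(a,y)\mapsto h_a(y)$ is a
submersion over $M_1$. Let $\nu$ be a compactly supported top degree form on
the ball with integral $1$. Integrating $\nu$ over the fibers of the
submersion gives a closed $n$-form $\omega_Y$ on $M_1$ which is Poincar\'e
dual to $Y$.

Apply the area formula on the fiber product of this submersion with $f$, and
likewise with $F$. It shows that almost every $h_a$ is generic and that
\[
T(\omega_Y)=\pm\int\bigl(f\cdot(Y,h_a)-F\cdot(Y,h_a)\bigr)\,\nu(a).
\]
This vanishes by Lemma~\ref{inter}. Hence $T$ vanishes on all closed forms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
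Suppose that $\Gamma$ fixes a point at infinity. Moving each point of $X$ a
distance $t$ towards it is an equivariant homotopy. Since $\sec\le-1$, it
multiplies $n$-dimensional volumes by at most $e^{-(n-1)t}$. So
$\mass(F)=0$.

Otherwise Theorem~\ref{schwarz} applies. By the inequality between the
arithmetic and geometric means,
\begin{equation}\label{amgm}
\sigma(P)\ge\sum_{i\ne j}s_is_j\ge n(n-1)J(P)^{2/n}.
\end{equation}
Therefore
\[
\mass(F)\le\int_ZJ(df)\le\int_N\Bigl(\frac{\scal_g^-+\eta}{n(n-1)}\Bigr)^{n/2}.
\]
Let $\eta\to0$.
\end{proof}

\section{The case of equality}\label{s5}

Assume the hypotheses of Theorem~\ref{equal}. Since $\mass(F)>0$, the group
$\Gamma$ fixes no point at infinity. Put $e=e(1)$. In this section constants
do not depend on $\eta$.

\begin{lem}\label{einstein}
We have $\Ric_g=-(n-1)g$.
\end{lem}

\begin{proof}
Let $g_t$ be the Ricci flow starting at $g$, and put $\tau=1+2(n-1)t$. The
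maximum principle gives $\scal_{g_t}\ge-n(n-1)/\tau$. So $g_t/\tau$ has scalar
curvature at least $-n(n-1)$ and nonincreasing volume. By Theorem~\ref{main}
this volume is constant, which forces $\scal_{g_t}=-n(n-1)/\tau$. The equation
$\partial_t\scal=\Delta\scal+2|\Ric|^2$ now shows that the traceless Ricci
tensor vanishes.
\end{proof}

Let $f_\eta$ and $Z_\eta$ be as in Proposition~\ref{fix}. As $\eta\to0$ we have
$J(df_\eta)\le1+o(1)$ almost everywhere on $Z_\eta$, while
$\int_{Z_\eta}J(df_\eta)\ge\vol(N)$. So $J(df_\eta)\to1$ in measure, and
\eqref{amgm} is asymptotically an equality. Thus $s_is_j\to1$ in measure for
$i\ne j$. Since $n\ge3$,
\begin{equation}\label{sto1}
s_i(df_\eta)\to1\quad\text{in measure},\qquad i=1,\dots,n .
\end{equation}
By Lemmas~\ref{seq}(a) and \ref{lsc}, $e(w)\ge\int_{Z_\eta}w|df_\eta|_1$.
Letting $\eta\to0$ gives
\begin{equation}\label{elow}
e\ge n\vol(N).
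\end{equation}
The sections $\log_Ff_\eta$ are uniformly bounded and have uniformly bounded
variation. So along a sequence $\eta\to0$ the maps $f_\eta$ converge almost
everywhere to an equivariant map $f_0$ with $d(f_0,F)\le D$.

\begin{lem}\label{bochner}
The map $f_0$ is of class $W^{1,2}$, and $\int_N|df_0|^2\le e$.
\end{lem}

\begin{proof}
Fix a small $t>0$. For a unit vector $\xi\in T_x\hN$ put $x'=\exp_x(t\xi)$.
Let $\Pi_\xi\colon T_x\hN\to T_{x'}\hN$ be the derivative of $x'$ with respect
to $x$, with $\xi$ moved by parallel transport. If $\xi'$ is the velocity at
$x'$, the Jacobi equation gives
\[
\Pi_\xi\Pi_\xi^*=I-t^2R^N(\cdot,\xi')\xi'+O(t^3).
\]
We have $|P\Pi_\xi|_1\le\frac12\sum s_i(1+|\Pi_\xi^*b_i|^2)$. The geodesic flow
preserves the Liouville measure. Hence Lemma~\ref{einstein} gives
\begin{equation}\label{ric}
\int_N\av_\xi|du_k(x')\Pi_\xi|_1
\le\Bigl(1+\frac{n-1}{2n}t^2+Ct^3\Bigr)\int_N|du_k|_1 .
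\end{equation}

Fix $\eta$ and apply Lemma~\ref{seq}(d) to
$V_k(x)=-\av_\xi\log_{u_k(x)}u_k(x')$. Its derivative is
\[
\nabla V_k=\av_\xi\bigl(H_{u_k(x')}\,du_k(x)-L_{u_k(x)}\,du_k(x')\Pi_\xi\bigr).
\]
Replacing $w$ by $1$ costs at most $C\eta$, so
\[
\int_N\av_\xi\tr\bigl(H_{u_k(x')}S_k(x)\bigr)
\le\int_N\av_\xi|L_{u_k(x)}\,du_k(x')\Pi_\xi|_1+C\eta+o(1).
\]
The square root is operator monotone, so $S(P\Pi_\xi)\ge(1-Ct^2)S(P)$. By
\eqref{LP},
\[
|LP\Pi_\xi|_1\le|P\Pi_\xi|_1-\tfrac12(1-Ct^2)\tr\bigl((I-L^*L)S(P)\bigr).
\]
Insert this and use \eqref{ric}. In the term containing $I-L^*L$, interchange
$x$ and $x'$ by the measure preserving map $(x,\xi)\mapsto(x',-\xi')$. Since
$G=(H-I)+\frac12(I-L^*L)$, we get
\[
(1-Ct^2)\int_N\av_\xi\tr\bigl(G_{u_k(x')}(u_k(x))S_k(x)\bigr)
\le\Bigl(\frac{n-1}{2n}t^2+Ct^3\Bigr)e+C\eta+o(1).
\]
Let $k\to\infty$. By Proposition~\ref{fix}(c), Lemma~\ref{lsc} applies with
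\[
C_\infty(x)=\av_\xi1_{Z_\eta}(x')\,G_{f_\eta(x')}(f_\eta(x)).
\]
Comparison with hyperbolic space gives
\[
G_y\ge\gamma(r_y)(I-dr_y\otimes dr_y),\qquad
\gamma(r)=r\coth r-\frac12\Bigl(1+\frac{r^2}{\sinh^2r}\Bigr).
\]
The function $\gamma$ is positive for $r>0$, and
$\gamma(r)=\frac12r^2+O(r^4)$. Thus
$\tr(G_yS(P))\ge\gamma(r_y)(\sum s_i-\max s_i)$. Let $\eta\to0$ and use
\eqref{sto1} and Fatou's lemma. The result is
\[
\int_N\av_\xi\gamma\bigl(d(f_0(x),f_0(x'))\bigr)
\le\Bigl(\frac{t^2}{2n}+Ct^3\Bigr)e .
\]
The distances occurring here are bounded. So the difference quotients of
$f_0$ are bounded in $L^2$, and $f_0\in W^{1,2}$. Then
$t^{-1}d(f_0(x),f_0(x'))\to|df_0(\xi)|$ in measure on the unit tangent
bundle. Since $\av_\xi|df_0(\xi)|^2=|df_0|^2/n$, Fatou's lemma finishes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{equal}]
Smoothing the bounded section $\log_Ff_0$ shows that $\int|df_0|_1\ge e$. Let
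$s_i$ be the singular values of $df_0$. By Lemma~\ref{bochner} and
\eqref{elow},
\[
\int_N\sum_i(s_i-1)^2=\int_N|df_0|^2-2\int_N|df_0|_1+n\vol(N)
\le n\vol(N)-e\le0 .
\]
So $f_0$ is Lipschitz, $df_0$ is isometric almost everywhere, and
$e=n\vol(N)$. Every equivariant Lipschitz map $u$ satisfies
\[
\int_N|du|^2\ge\int_N(2|du|_1-n)\ge n\vol(N)=\int_N|df_0|^2 .
\]
Hence $f_0$ is harmonic and therefore smooth. It is a minimal isometric
immersion homotopic to $F$. If $\mathrm{II}$ is its second fundamental form,
the Gauss equation reads
\[
-n(n-1)=\sum_{i\ne j}\sec(a_i,a_j)-|\mathrm{II}|^2
\]
for every orthonormal tangent frame $(a_i)$. Since $\sec\le-1$, we get
$\mathrm{II}=0$, and all tangent planes have curvature $-1$.
\end{proof}

\section{Examples}\label{s6}

We use the following consequence of the solution of the Yamabe problem. If
$\int_N(\scal_g^-)^{n/2}\ge a>0$ for every metric $g$, then
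$\Yam(N)\le-a^{2/n}$. To see it, apply the hypothesis to a Yamabe minimizer
in each conformal class.

\subsection{Sharpness and minimizing submanifolds}\label{ex1}

Let $N=\mathbb H^n/\Gamma$ be closed and oriented. Let $\Gamma$ act on
$\mathbb H^m\supseteq\mathbb H^n$ in the standard way, and let $F$ be the
inclusion into $M=\mathbb H^m/\Gamma$. The nearest point projection $M\to N$ is
$1$-Lipschitz. Pulling back the volume form shows that $\mass(F)=\vol(N)$.
Condition \eqref{spin} holds since $N$ is a $K(\Gamma,1)$. So
Theorem~\ref{main} is sharp for all $m\ge n$.

More generally, let $\sec_M\le-1$ and let $N\subseteq M$ be a closed connected
oriented submanifold which satisfies \eqref{spin} and minimizes volume in its
real homology class. Theorem~\ref{main} gives $\Yam(N)<0$ and
\[
\vol(N)\le\Bigl(\frac{|\Yam(N)|}{n(n-1)}\Bigr)^{n/2}.
\]
This is the counterpart of the bound $2\pi|\chi|$ for the area of a closed
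minimal surface in $M$.

\subsection{Cycles in complex hyperbolic manifolds}\label{ex2}

\begin{proof}[Proof of Theorem~\ref{thom}]
Let $\omega$ be the K\"ahler form of $M$ and write $n=2k$. We claim that every
metric $g$ on $N$ satisfies
\begin{equation}\label{kahler}
\Bigl|\int_NF^*\frac{\omega^k}{k!}\Bigr|
\le\int_N\Bigl(\frac{\scal_g^-}{n(n+2)}\Bigr)^{k}.
\end{equation}
If $\Gamma$ fixes a point at infinity, the left side vanishes as in the proof
of Theorem~\ref{main}. Otherwise it suffices, by Theorem~\ref{schwarz}, to
prove a pointwise inequality.

For $P=\sum s_i\,a_i\otimes b_i^*$ put $\omega_{ij}=\omega(a_i,a_j)$ and
$\tau=|\Pf(\omega_{ij})|^{1/k}\le1$. Then
$|P^*\omega^k/k!|=J(P)\tau^k$ and $\sec(a_i,a_j)=-1-3\omega_{ij}^2$. A
skew-symmetric $n\times n$ matrix $B$ satisfies $|B|^2\ge n|\Pf B|^{2/k}$.
Apply this to $B_{ij}=\sqrt{s_is_j}\,\omega_{ij}$ and use \eqref{amgm}. We get
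\[
\sigma(P)\ge nJ(P)^{1/k}(n-1+3\tau^2)\ge n(n+2)J(P)^{1/k}\tau .
\]
The last step holds because
\[
n-1+3\tau^2-(n+2)\tau=(1-\tau)(n-1-3\tau)\ge0\qquad\text{for }n\ge4 .
\]
This proves \eqref{kahler}.

The left side of \eqref{kahler} equals $\vol(\Sigma)$. Hence
$\Yam(N)\le-n(n+2)\vol(\Sigma)^{2/n}$. This applies to $N=\Sigma$ as well,
since $\Sigma$ is aspherical and its immersion is injective on $\pi_1$. The
induced metric on $\Sigma$ has constant scalar curvature $-n(n+2)$, so it is a
Yamabe minimizer. Therefore equality holds for $\Sigma$.
\end{proof}

\end{document}
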